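\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\long\def\state#1#2{\medskip\par\noindent{\bf #1} {\it #2}\par\medskip}

\newcommand\Hyp{\mathbb H}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\Chat{\widehat{\mathbb C}}
\newcommand\PP{\mathcal P}
\newcommand\QQ{\mathcal Q}
\newcommand\RR{\mathcal R}
\newcommand\ep{\epsilon}
\newcommand\hhat{\widehat}
\DeclareMathOperator\Area{Area}
\DeclareMathOperator\Vol{Vol}
\DeclareMathOperator\Jac{Jac}
\DeclareMathOperator\hull{hull}
\DeclareMathOperator\cost{cost}
\DeclareMathOperator\Fr{Fr}

\begin{document}

\title[Ending laminations and wild ends]{An ending lamination theorem for infinitely generated Kleinian groups}
\author{Claude}
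\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Ending Lamination Theorem to hyperbolic 3-manifolds whose fundamental group need not be finitely generated. We assume that the non-cuspidal part has countably many ends, and that each end is either tame or cut off by incompressible surfaces of bounded Euler characteristic. Such a manifold is determined by its topology and the invariants of its tame ends. There is no restriction on the topology between the surfaces, on the injectivity radius or on the cusps. In place of a model manifold, the proof uses the barycenter method and a minimization of enclosed volume.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Ending laminations and wild ends}

Thurston conjectured that a hyperbolic 3-manifold with finitely generated fundamental group can be recovered from its topology and a list of invariants attached to its ends. Brock, Canary and Minsky \cite{BCM}, building on \cite{Minsky}, proved this for manifolds with incompressible ends. A proof of the general case is given by Bowditch \cite{Bowditch}. When the fundamental group is infinitely generated, an end need not have a product neighborhood, and it is not clear what its invariant should be. In this paper we show that a large class of such ends needs no invariant at all.

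Let $N=\Hyp^3/\Gamma$ be an oriented hyperbolic 3-manifold with $\Gamma$ non-abelian, and let $N^0$ be the complement of the standard open cusp neighborhoods. A \emph{cut} is a compact, two-sided, properly embedded surface in $N^0$, not necessarily connected, whose components have negative Euler characteristic and whose boundary curves are essential in $\partial N^0$. A \emph{region} is a closed subset $U\subset N^0$ which is a codimension-zero submanifold and whose frontier $\Fr U$ is a cut or empty.

An end of $N^0$ is \emph{tame} if it has a neighborhood $R\times[0,\infty)$ whose frontier $R\times\{0\}$ is a cut. Such an end has the usual end invariant, a conformal structure or an ending lamination. An end has \emph{bounded genus} if it has a neighborhood basis of regions $U_1\supset U_2\supset\cdots$ whose frontiers are incompressible in $N$ and satisfy
$$\sup_i|\chi(\Fr U_i)|<\infty.$$
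The bound may depend on the end. In this paper a \emph{wild} end is an end of bounded genus which is not tame.

\state{Ending Lamination Theorem for Ends of Bounded Genus.}{Let $N$ and $N'$ be oriented hyperbolic 3-manifolds with non-abelian fundamental groups. Suppose that $N^0$ has at most countably many ends, each of which is tame or of bounded genus. If $\phi:N^0\to (N')^0$ is an orientation-preserving homeomorphism which preserves the invariants of the tame ends, then there is an isometry $N\to N'$ in the homotopy class of $\phi$.}

If $\Gamma$ is finitely generated then $N^0$ has finitely many ends, all tame \cite{Agol,CG}, so the statement contains the classical theorem. We use the classical theorem once, in Lemma \ref{bilipschitz}, to compare degenerate tame ends. If these ends are incompressible, the surface group case in \cite{BCM} suffices. If there are none, it is not used.

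The closest earlier results are of two kinds. Ohshika and Soma \cite[Theorem D]{OS} proved an ending lamination theorem when $N$ and $N'$ are both geometric limits of Kleinian surface groups. Such manifolds embed in the product of a surface and an interval. Brock, Minsky, Namazi and Souto \cite{BMNS} proved uniqueness of the hyperbolic metric for infinite gluings of pieces from a finite list, when the gluing maps have bounded combinatorics and large height. (They allow compressible pieces and uncountably many ends, so their theorem is not a special case of ours.) Both proofs build a bilipschitz model and use an upper bound for the injectivity radius on the convex core. Under our hypotheses the pieces between successive cuts may be arbitrarily complicated, and neither a model nor such a bound is available.

\subsection{Corollaries}

When there are no tame ends we obtain an analogue of Mostow's theorem in infinite volume. No quasiconformal or bilipschitz comparison between the two manifolds is assumed.

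\state{Rigidity Theorem.}{If $N^0$ has at most countably many ends and all of them are wild, then every homeomorphism $N^0\to(N')^0$ is homotopic to an isometry.}

Cremaschi \cite{Cremaschi}, extending work of Souto and Stover \cite{SS}, determined which 3-manifolds with an exhaustion by hyperbolizable pieces with incompressible boundary of bounded genus are hyperbolic. Combining his existence theorem with ours gives the following.

\state{Gluing Theorem.}{Let $M_1,M_2,\ldots$ be compact, oriented, irreducible, atoroidal and acylindrical 3-manifolds with incompressible boundary, all of whose boundary components have genus between $2$ and $g$. Glue all their boundary components in pairs, by arbitrary orientation-reversing homeomorphisms, in the pattern of a tree with at most countably many ends. The resulting manifold has a complete hyperbolic metric, which is unique up to an isometry homotopic to the identity.}

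In Section \ref{corollaries} we also show that the bound on Euler characteristics cannot be omitted from the main theorem, even when $N^0$ has only one end.

\subsection{Outline of the proof}

The barycenter method of Besson, Courtois and Gallot \cite{BCG} gives maps $F:N\to N'$ and $F':N'\to N$ with $|\Jac|\le1$. We must show that the \emph{defect} $D=1-|\Jac F|$ vanishes. The use of volume to prove an ending lamination theorem is due to Soma \cite{Soma}, who treated the finitely generated case by the Gromov--Thurston method.

\subsubsection*{Bounded defect}
A cut which has bounded geometry in $N$ might be badly distorted in $N'$, and we make no attempt to estimate this distortion. Instead we show that $F$ takes any surface of bounded area to a surface which can be straightened by sweeping out a bounded volume. We apply this to a surface which nearly minimizes the enclosed volume, counted with absolute multiplicity. Since the same can be done with $F'$, the two minima differ by a bounded amount. It follows that the integral of $D$ over the enclosed set is bounded in terms of the Euler characteristic of the cut. This is the main technical result, Theorem \ref{bounded defect}.

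\subsubsection*{Wild ends}
In Section \ref{wild} we show that the convex cores associated to the cuts of a wild end leave every compact set. The minimizing surfaces lie in these cores, so they enclose more and more of the end.

\subsubsection*{From bounded defect to zero defect}
If $D$ is integrable over an end, then $F$ is nearly an isometry far out in its thick part. The bounded error above can then be made arbitrarily small (Section \ref{cheap}). This allows us to treat the ends one at a time, by induction on Cantor--Bendixson rank, as He and Schramm \cite{HS1} treat the boundary components of a countably connected domain.

\subsection{The general case}

We expect the theorem to hold without the countability hypothesis, which would cover all the manifolds in \cite{Cremaschi}. We do not prove this. The errors in our estimate add up over the cuts, and the argument gives nothing for a tree of pieces which keeps branching in every direction. We also do not treat non-tame ends which can be cut off only by compressible surfaces.

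\section{Background}

We fix $N$, $N'$ and $\phi$ as in the main theorem. By Mostow--Prasad rigidity we may assume that $N$ and $N'$ have infinite volume. We take $\phi$ to be smooth, extend it radially over the cusps, and lift it to $\Hyp^3$. This determines an isomorphism $\theta:\Gamma\to\Gamma'$ such that $\theta$ and $\theta^{-1}$ preserve parabolics. The hypotheses are symmetric in $N$ and $N'$, so each statement below also holds with their roles exchanged.

\subsection{Cuts and walls}

For $X\subset N^0$ let $\hhat X$ be its preimage under the radial retraction $N\to N^0$. If $S$ is a cut then $\hhat S$ is a surface of finite type, and we equip it with a complete hyperbolic metric of finite area which is bilipschitz to the induced metric. The components of the preimage of $\hhat S$ in $\Hyp^3$ are the \emph{walls} of $S$. They divide $\Hyp^3$ into \emph{chambers}, and the dual graph is a tree. In particular:
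\begin{equation}\label{tree}
\text{an element preserving two chambers preserves each wall between them.}
\end{equation}
We write $\Gamma_P$ for the stabilizer of a wall $P$. For $H\subset\Gamma$ we write $N_H=\Hyp^3/H$, and $\hull(H)$ for the convex hull of the limit set of $H$.

\subsection{Pinned points and small annuli}

A point $x\in\Hyp^3$ is \emph{$L$-pinned} by $H\subset \Gamma$ if two non-commuting elements of $H$ move $x$ a distance at most $L$. The next two lemmas are standard.

\begin{lemma}\label{pinned}
\begin{enumerate}
\item If $x$ is $L$-pinned by $H$, then the injectivity radius of $N$ at $x$ is bounded below, and the distances from $x$ to $\hull(H)$ and to the preimage of $N^0$ are bounded above, in terms of $L$.
\item The set of points moved at most $L$ by two given non-commuting elements of $\Gamma$ has diameter bounded in terms of $L$.
\item Let $X$ be a complete hyperbolic surface of finite area whose boundary components, if any, are geodesics of length at most $\ell$. If no essential loop at $p\in X$ is shorter than $\ep$, then there are two non-commuting loops at $p$ with lengths bounded in terms of $\chi(X)$, $\ell$ and $\ep$.
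\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from the Margulis lemma and the exponential contraction of the projection to $\hull(H)$. The set in (2) is convex. If its diameter were unbounded, a geometric limit would give a discrete, torsion-free, non-abelian group fixing the endpoint of a ray, which is impossible. Part (3) follows from the bound on the area of $X$.
\end{proof}

\begin{lemma}\label{annuli}
Let $\gamma\in\Gamma$. Two loops in $\Hyp^3/\langle\gamma\rangle$ representing $\gamma$, of lengths $\ell_1$ and $\ell_2$, bound a Lipschitz annulus of area at most $2(\ell_1+\ell_2)$. If $\gamma$ is parabolic, the first loop also bounds a Lipschitz map of a hyperbolic cusp, with area at most $\ell_1$.
\end{lemma}

\begin{proof}
If $\gamma$ is loxodromic, join each loop to the closed geodesic by perpendiculars, and then join the projections within the geodesic. If $\gamma$ is trivial, cone to a point. If $\gamma$ is parabolic, push the loops vertically onto a very high horosphere, and either join them there or continue upward.
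\end{proof}

\subsection{Pleated surfaces and tame ends}\label{tame}

A pleated surface is in particular a 1-Lipschitz map from a complete hyperbolic surface of finite area, taking cusps to cusps, and it lies in the convex core of the group that it carries. Pointed pleated surfaces of bounded Euler characteristic subconverge if the injectivity radii at the basepoints are bounded below. A Kleinian surface group admits a pleated surface in its homotopy class, and its convex core is bounded by $\pi_1$-injective pleated subsurfaces. See \cite{Thurston,CEG}.

Let $e$ be a tame end with neighborhoods $U_n=R\times[n,\infty)$, and let $H$ be the image of $\pi_1(R)$ in $\Gamma$. Then $U_0$ lifts to a neighborhood of an end of $N_H^0$. By Bonahon \cite{Bonahon} and Canary \cite{CanaryEnds} there are two possibilities.
\begin{itemize}
\item The end is \emph{geometrically finite}. It faces a component $\Delta$ of the domain of discontinuity of $\Gamma$, with stabilizer $H$. Its invariant is the Riemann surface $\Delta/H$, which has finite area and completes $\hhat U_0$ to $\hhat R\times[0,\infty]$.
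\item The end is \emph{degenerate}. For each $n$ there is a pleated surface in $\hhat U_n$ which is homotopic within $\hhat U_n$, preserving cusps, to $\hhat R\times\{n\}$. Its invariant is an ending lamination.
\end{itemize}
Let $\Omega_*\subset\Chat$ be the union of the components which face geometrically finite ends. By hypothesis there is a $\theta$-equivariant conformal bijection $f:\Omega_*\to\Omega'_*$.

We use the Covering Theorem \cite{Thurston,CanaryCover} in the following form. If $H\subset\Gamma$ is finitely generated, then each degenerate end of $N_H^0$ has a neighborhood which, after adjusting cusp neighborhoods, finitely covers a neighborhood of a degenerate tame end of $N^0$.

\begin{lemma}\label{bilipschitz}
If $H$ is the group of a degenerate end, then there is a bilipschitz homeomorphism $\Psi$ of $\Hyp^3$ which is equivariant for $\theta|_H$.
\end{lemma}

\begin{proof}
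The map $\phi$ lifts to a homeomorphism $N_H\to N'_{\theta(H)}$ which takes cusps to cusps. By the Covering Theorem, applied to both manifolds, it matches the degenerate ends and their ending laminations. If the end is incompressible, then $H$ is a Kleinian surface group and the conclusion is \cite[Lemma 9.1]{BCM}. In general the proof of that lemma applies: deform $H$ quasiconformally to match the conformal boundaries, and use the Ending Lamination Theorem for finitely generated groups \cite{Bowditch}.
\end{proof}

\section{Barycenters}

\subsection{A space of measures}

Following \cite{BCG}, we regard measures as points of a Hilbert sphere. For probability measures $\nu,\nu'$ on a measurable space, put $\lambda=\nu+\nu'$ and
$$d(\nu,\nu')^2=3\int\Big(\sqrt{d\nu/d\lambda}-\sqrt{d\nu'/d\lambda}\Big)^2d\lambda .$$
If $\kappa(\xi)$ is a measurable family of probability measures, then by Cauchy--Schwarz
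\begin{equation}\label{averaging}
\nu\mapsto\int\kappa(\xi)\,d\nu(\xi)\quad\text{does not increase } d.
\end{equation}

Let $\PP$ be the space of non-atomic probability measures on $\Chat$ with this metric. It is a subset of a Hilbert space, so a Lipschitz map $a$ from a manifold to $\PP$ has a pullback metric $g_a$ almost everywhere, and hence a length, area or volume. If the domain is a Riemann surface, then $a$ has an energy $E(a)=\frac12\int\operatorname{tr}g_a\ge\Area(a)$.

Fix $o\in\Hyp^3$ and let $b_\xi$ be the Busemann function of $\xi\in\Chat$ vanishing at $o$. The visual measure at $x$ is $\mu(x)=e^{-2b_\xi(x)}\mu(o)$. Since the mean of $\langle v,\xi\rangle^2$ over the unit sphere is $|v|^2/3$, the map $\mu:\Hyp^3\to\PP$ is 1-Lipschitz.

The \emph{barycenter} $\beta(\nu)$ of $\nu\in\PP$ is the minimum point of the strictly convex function $\int b_\xi\,d\nu(\xi)$ \cite{DE,BCG}. The map $\beta:\PP\to\Hyp^3$ is equivariant and locally Lipschitz. For $\nu=\mu(y)$ the function to be minimized is an increasing function of the distance to $y$. So $\beta\mu$ is the identity, and the barycenter of a convex combination of measures $\mu(y_j)$ lies in the convex hull of the points $y_j$.

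\begin{lemma}[Besson--Courtois--Gallot]\label{jacobian}
If $a$ is a Lipschitz map from a 3-manifold to $\PP$, then the volume element of $\beta a$ is at most that of $a$.
\end{lemma}

\begin{proof}
Let $e(\xi)$ be the unit vector at $\beta(\nu)$ pointing to $\xi$, let $\mathsf H=\int e\otimes e\,d\nu$, and let $\psi=\sqrt\nu$. Differentiating $\int e\,\psi^2=0$ gives
\begin{equation}\label{derivative}
(I-\mathsf H)\,d\beta(\dot\psi)=2\int e\,\psi\dot\psi .
\end{equation}
By Cauchy--Schwarz the ratio of the two volume elements is at most
$$q(\mathsf H)=\frac{8}{3\sqrt3}\,\frac{(\det\mathsf H)^{1/2}}{\det(I-\mathsf H)} .$$
For positive matrices of trace 1 we have $q\le1$, with equality only at $I/3$ \cite[Appendix B]{BCG}.
\end{proof}

The \emph{join} of two maps $a,b:Z\to\PP$ is the homotopy
$$(a*b)(z,\tau)=\cos^2\!\tau\;a(z)+\sin^2\!\tau\;b(z),\qquad 0\le\tau\le\pi/2 .$$
By (\ref{averaging}) we have $g_{a*b}\le g_a+g_b+3\,d\tau^2$. So if $Z$ is a curve, the area of $a*b$ is at most three times the sum of the two lengths. If $Z$ is a surface, then for every conformal structure on $Z$
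\begin{equation}\label{join}
\Vol(a*b)\le 3\Area(g_a+g_b)\le3\big(E(a)+E(b)\big).
\end{equation}
The join of equivariant maps is equivariant. We always measure an equivariant map on the quotient of its domain.

Given an isometry $\gamma$, a point $y\in\Hyp^3$, and numbers $\omega\ge1$ and $t\in\R$, put
\begin{equation}\label{spread}
\sigma_y(\omega,t)=\frac{\sum_{k\in\Z} v_k^2\,\mu(\gamma^ky)}{\sum_{k\in\Z} v_k^2},\qquad v_k=\max\Big(0,\,1-\frac{|t-k|}{\omega}\Big).
\end{equation}
Then $\sigma_y(\omega,t+1)=\gamma\,\sigma_y(\omega,t)$. The vector $(v_k)\in\ell^2$ has norm comparable to $\omega^{1/2}$, and its partial derivatives have norm $O(\omega^{-1/2})$. By (\ref{averaging}), both partial derivatives of $\sigma_y$ are therefore $O(1/\omega)$, with a constant independent of $\gamma$ and $y$.

\begin{lemma}\label{solid torus}
Let $V$ be a solid torus, and let the generator of $\pi_1(V)$ act on $\PP$ by an isometry $\gamma$ of $\Hyp^3$. For every $\eta>0$, an equivariant Lipschitz map $a:\partial\widetilde V\to\PP$ has an equivariant Lipschitz extension to $\widetilde V$ of volume at most $3\Area(a)+\eta$.
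\end{lemma}

\begin{proof}
Choose a smooth function $t:\widetilde V\to\R$ which increases by 1 under the generator, and let $b=\sigma_o(\omega,t)$. This map has zero volume. Attach a collar to $V$ and use $a*b$ on the collar. As $\omega\to\infty$ we have $g_b\to0$ uniformly, so (\ref{join}) gives the bound.
\end{proof}

\subsection{The natural map}

\begin{lemma}\label{kernel}
There is a measurable family $\kappa(\xi)$ of probability measures on $\Chat$, defined and $\theta$-equivariant for almost every $\xi\in\Chat$, with the following properties. On $\Omega_*$ it is the point mass at $f(\xi)$. Elsewhere it is supported on the limit set $\Lambda'$ of $\Gamma'$. The measure $\int\kappa\,d\mu(o)$ has no atoms.
\end{lemma}

\begin{proof}
Split $\Chat\setminus\Omega_*$ into its dissipative and conservative parts for Lebesgue measure. On a measurable fundamental domain for the dissipative part let $\kappa$ be a fixed non-atomic measure on $\Lambda'$, and extend equivariantly. The action of $\Gamma$ on $\Chat$ is amenable, so on the conservative part there is an equivariant measurable map $\kappa$ to the probability measures on $\Lambda'$ \cite[\S4.3]{Zimmer}.

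Suppose that $z$ is an atom of $\int\kappa\,d\mu(o)$. Then for some $c>0$ the set $Y$ of points $\xi$ in the conservative part with $\kappa(\xi)(\{z\})>c$ has positive measure. The group $G=\{\gamma:\theta(\gamma)z=z\}$ is abelian and preserves $Y$, so $Y$ contains a measurable fundamental domain $Y_0$ for $G$. Almost every point lies in at most $1/c$ of the sets $\gamma Y$, $\gamma\in\Gamma/G$, and hence in at most $1/c$ of the sets $\gamma Y_0$, $\gamma\in\Gamma$. This contradicts conservativity.
\end{proof}

Define
$$\Phi(x)=\int\kappa\,d\mu(x),\qquad F=\beta\Phi,\qquad D=1-|\Jac F| .$$
The map $\Phi:\Hyp^3\to\PP$ is $\theta$-equivariant and 1-Lipschitz. The map $F$ is smooth, and $0\le D\le1$ by Lemma \ref{jacobian}. Both $F$ and $D$ descend to $N$. We define $\Phi'$, $F'$ and $D'$ in the same way from $\phi^{-1}$.

Let $\pi$ be the measure on $\Chat\times\Chat$ whose first marginal is $\mu(o)$ and whose conditional measures are $\kappa(\xi)$. Then $F(x)$ is the critical point of $\int b_{\xi'}\,e^{-2b_\xi(x)}d\pi(\xi,\xi')$. The implicit function theorem gives the following.
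\begin{itemize}
\item[(*)] If a sequence of such measures converges weakly to the measure carried by the graph of an isometry fixing $o$, then the corresponding maps converge to that isometry in $C^1$ on compact sets.
\end{itemize}
We say that $F$ is \emph{asymptotically isometric} along a sequence $x_n$ if the following holds. Compose $F$ on both sides with isometries so that $x_n$ and $F(x_n)$ become $o$. Then every subsequence of these maps has a further subsequence converging to an isometry in $C^1$ on compact sets.

\begin{lemma}\label{near isometry}
If $D(x_n)\to0$, then $F$ is asymptotically isometric along $x_n$, and hence along any sequence at bounded distance from $x_n$. If $D$ vanishes at some point, then $F$ is an isometry.
\end{lemma}

\begin{proof}
Normalize as above, obtaining measures $\pi_n$, and identify $\Chat$ with the unit sphere at $o$. By (\ref{derivative}) the derivative at $o$ is $2(I-\mathsf H_n)^{-1}\mathsf B_n$, where $\mathsf B_n=\int\xi'\otimes\xi\,d\pi_n$. We have $q(\mathsf H_n)\to1$. The upper limit of $q$ at singular matrices is at most $4/(3\sqrt3)<1$, so $\mathsf H_n\to I/3$ and $|\det\mathsf B_n|\to1/27$. By the singular value decomposition there are orthogonal maps $O_n$ with
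$$\int\langle\xi',O_n\xi\rangle\,d\pi_n\ge3|\det\mathsf B_n|^{1/3}\longrightarrow1 .$$
Thus $\int|\xi'-O_n\xi|^2d\pi_n\to0$, and (*) applies. For the last statement take a constant sequence.
\end{proof}

\section{Wild ends}\label{wild}

In this section we show that the subgroups carried by the cuts of a wild end move out to infinity. Product regions which persist through an exhaustion, and their relation to parabolics, are studied in detail in \cite{Cremaschi}. We give a direct proof of what we need.

\subsection{Windows}

Give each incompressible cut an auxiliary hyperbolic metric with geodesic boundary. Then every non-trivial element of $\Gamma_P$ has an axis in the wall $P$. Two elements \emph{cross in $P$} if their axes meet transversely. If $P$ and $Q$ are distinct walls of an incompressible cut and $\Gamma_P\cap\Gamma_Q$ is non-abelian, let $C_{PQ}\subset P$ be the convex hull of the axes of this group. The next lemma is a form of the theory of characteristic submanifolds.

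\begin{lemma}\label{windows}
Suppose that $A=\Gamma_P\cap\Gamma_Q$ is non-abelian.
\begin{enumerate}
\item Two elements of $A$ cross in $P$ if and only if they cross in $Q$.
\item Let $Q'\ne Q$ be another such wall on the same side of $P$. If neither of $Q,Q'$ separates the other from $P$, then $C_{PQ}$ and $C_{PQ'}$ have disjoint interiors.
\item The interior of $C_{PQ}/A$ embeds in $P/\Gamma_P$ as a subsurface bounded by closed geodesics.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q'$ be as in (2), or equal to $Q$. Suppose that $a\in A$ and $b\in\Gamma_P\cap\Gamma_{Q'}$ cross in $P$. Consider the walls in the $\Gamma_P$-orbits of $Q$ and $Q'$. If $Q'$ is a translate of $Q$, none of these separates another from $P$, since the same number of walls lies between $P$ and each of them. In the general case of (2), we first reduce to the situation in which this non-separation holds: replace $Q$ and $Q'$ by the first walls at which the paths from $P$ to $Q$ and to $Q'$ in the dual tree differ. These are equally far from $P$, and by (\ref{tree}) they are preserved by $a$ and $b$ respectively.

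Thus $P$ and these walls bound a simply connected $\Gamma_P$-invariant submanifold $V$. Join the axes of $a$ in $P$ and $Q$ by an $a$-equivariant map of a strip into $V$, and do the same for $b$, $P$ and $Q'$. Since $\langle a\rangle\cap\langle b\rangle$ is trivial and $\Gamma$ acts properly, the pairs of points of the two strips with the same image form a compact set. In general position it is a 1-manifold. One of its endpoints is the crossing in $P$, so there is another. Hence $Q=Q'$, and $a$ and $b$ cross in $Q$. This proves (1).

If $C_{PQ}$ and $C_{PQ'}$ have overlapping interiors then their limit sets link. Endpoints of axes are dense among pairs of limit points, so two axes cross. This proves (2). Applying (2) to the translates of $Q$ shows that the interior of $C_{PQ}/A$ embeds. It has finite area, and (3) follows.
\end{proof}

\subsection{Escape of convex cores}

Let $e$ be a wild end. Choose its neighborhoods so that $U_{i+1}\subset\operatorname{int}U_i$, and put $S_i=\Fr U_i$.

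\begin{theorem}\label{no windows}
For each $i$ and all sufficiently large $k$, the stabilizers of a wall of $S_i$ and a wall of $S_k$ have abelian intersection.
\end{theorem}

\begin{proof}
Suppose that this fails for some $i$. We will show that $e$ is tame.

\medskip\noindent\emph{A persistent subsurface.}
There is a wall $P_i$ of $S_i$ whose stabilizer shares a non-abelian subgroup with that of a wall of $S_k$, for infinitely many $k$. For $k>i$ let $\QQ_k$ be the set of walls $Q$ of $S_k$ such that $\Gamma_{P_i}\cap\Gamma_Q$ is non-abelian and no wall of $S_k$ separates $Q$ from $P_i$. By (\ref{tree}), passing to the first wall of $S_k$ on the way from $P_i$ to a given wall shows that each $\QQ_k$ is non-empty, and defines equivariant maps $\QQ_{k+1}\to\QQ_k$. By Lemma \ref{windows}(2), each $\QQ_k$ has finitely many $\Gamma_{P_i}$-orbits. K\"onig's lemma now gives walls $P_k\in\QQ_k$ such that $P_k$ separates $P_i$ from $P_{k+1}$.

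Write $H_k=\Gamma_{P_k}$. By (\ref{tree}), $H_j\cap H_k\subset H_l$ whenever $j<l<k$. So for fixed $j$ the groups $H_j\cap H_k$ decrease with $k$. They are carried by subsurfaces of $S_j$, and therefore stabilize to a non-abelian group $A_j$. The groups $A_j$ increase with $j$, and any finite number of them are carried by nested subsurfaces of a single $S_k$. Since $\chi(S_k)$ is bounded, they also stabilize. Thus there is a group $A$ such that
\begin{equation}\label{stable}
H_j\cap H_k=A\quad\text{for all large $j$ and all $k\ge k(j)$.}
\end{equation}
For large $k$ the group $A$ is carried by a subsurface $C_k/A$ of $S_k$. The peripheral elements of this subsurface are those which cross no element of $A$. By Lemma \ref{windows}(1), they do not depend on $k$.

\medskip\noindent\emph{The subsurface is a whole component.}
We claim that $A=H_k$ for all large $k$. Otherwise there are a primitive peripheral element $\gamma\in A$ and an infinite set $I$ such that $\gamma$ is not peripheral in $S_k$ for $k\in I$. Cut $P_k$ along the $H_k$-orbit of the axis of $\gamma$. Let $W_k$ be the piece adjacent to this axis on the side opposite to $C_k$. An element of $A$ preserving $W_k$ preserves the axis, so it commutes with $\gamma$.

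Realize the quotient of $W_k$ by a pleated surface whose ends coming from $\gamma$ are geodesic boundary components or cusps, according to the type of $\gamma$. If $\gamma$ is loxodromic let $Z$ be a single point of its axis in $\Hyp^3$. If $\gamma$ is parabolic let $Z$ be its horoball, a component of the preimage of $N\setminus N^0$. Lemma \ref{pinned}(3), applied on the boundary geodesic or on a short horocycle, gives points $x_k\in Z$ which are $L$-pinned by the stabilizer of $W_k$, with $L$ independent of $k\in I$. In particular there are elements $g_k\in H_k\setminus A$ with $d(x_k,g_kx_k)\le L$.

If $\gamma$ is parabolic and $j\in I$, then $P_j$ misses the horoball $Z$, because $\gamma$ is not peripheral in $S_j$. In either case a fixed path from $P_i$ to $Z$ misses $P_j$ for large $j$. So for large $j\in I$ and $k>j$, the wall $P_j$ separates $Z$ from $P_k$.

After passing to a subsequence of $k$, the projections of $x_k$ to $N$ either stay in a compact set or leave every compact set. In the first case choose $j\in I$ so large that their $L$-neighborhoods miss $\hhat U_j$. In the second case choose any large $j\in I$. The projections stay a bounded distance from $N^0$, so their $L$-neighborhoods eventually miss $\hhat S_j$. In both cases $g_k$ preserves the chamber of $S_j$ containing $x_k$, for large $k$. It also preserves $P_k$, so $g_k\in H_j$ by (\ref{tree}). This contradicts (\ref{stable}) and proves the claim.

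\medskip\noindent\emph{The end is tame.}
Let $R_k$ be the component of $S_k$ corresponding to $P_k$. For large $k$ these surfaces carry the same group with the same peripheral elements, so they are homotopic as maps of pairs into $(N^0,\partial N^0)$. They are disjoint and incompressible, so any two of them bound a product \cite[\S5]{Waldhausen}. Fix one of them, $R$. Infinitely many of the products between $R$ and $R_k$ leave $R$ on the same side, and these are nested. Since the $R_k$ converge to $e$, the union of these products is a neighborhood $R\times[0,\infty)$ of $e$.
\end{proof}

\begin{corollary}\label{escape}
Given $L$, $j$ and a compact connected 3-dimensional submanifold $K\subset N^0$ carrying a non-abelian group, the following hold for all large $k$ and for the stabilizer $H$ of any wall of $S_k$.
\begin{enumerate}
\item Every point which is $L$-pinned by $H$ projects into $\hhat U_j$.
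\item Every component of the preimage of $K$ in $N_H$ has infinite volume.
\item The preimage of $K$ in $N_H$ misses the convex core.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{no windows} and (\ref{tree}), for fixed $i$ and large $k$ no non-abelian subgroup of $H$ preserves a chamber of $S_i$ lying over $N\setminus\hhat U_i$.

An $L$-pinned point projects to within a bounded distance of $N^0$. So there is $i>j$ such that, if the projection is outside $\hhat U_j$, its $L$-neighborhood misses $\hhat U_i$. The elements which pin the point then preserve its chamber, and (1) follows. If a component in (2) had finite volume, it would be a finite cover of $K$. A non-abelian subgroup of $H$ would then preserve a lift of $K$ to $\Hyp^3$. Choosing $i$ so that $K$ misses $U_i$, we obtain (2).

By (1) and Lemma \ref{pinned}(3), for large $k$ the preimage of $K$ misses every $\pi_1$-injective pleated surface in $N_H$ with $|\chi|\le|\chi(S_k)|$. A component of this preimage which meets the convex core therefore lies in it. The component is closed and non-compact and lies in $N_H^0$, so it exits a degenerate end. It must then cross the pleated surfaces which exit that end. This contradiction proves (3).
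\end{proof}

\section{Fillings and the defect}

\subsection{Realizations and their cost}

Let $S$ be an oriented cut. A \emph{realization} of $S$ in $N$ is a Lipschitz $\Gamma$-equivariant map $h$ from the union of the walls of $S$ to $\Hyp^3$. A realization $h'$ in $N'$ is defined in the same way, with $\theta$-equivariance. We also regard these as maps from $\hhat S$ to $N$ and $N'$. Since they are Lipschitz, they have finite area and take a horocycle of length $\ep$ to a parabolic loop of length $O(\ep)$.

A \emph{filling} of a 2-cycle in $N$ is a function $u\in L^1(N)$ such that the current $u\cdot[N]$ has that cycle as its boundary. Two fillings differ by a constant. Since $N$ has infinite volume, the filling is unique.

The homotopy $\beta(\mu*\mu h)$ from the inclusion of $\hhat S$ to $h$ has finite volume, by (\ref{join}) and Lemma \ref{jacobian}. It moves points along geodesics, so it keeps short horocycles deep in the cusps. Its degree is therefore a filling $w_h$ of $h_*[\hhat S]-[\hhat S]$. We say that $h$ \emph{avoids} $K\subset N^0$ if $w_h=0$ on $K$. If $S$ is the frontier of a compact region $M$, with the boundary orientation, then $h$ has the filling
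$$u_h=1_{\hhat M}+w_h .$$
We define $u_{h'}\in L^1(N')$ in the same way, using $\phi(M)$.

\begin{lemma}\label{avoid}
Let $K\subset N^0$ be compact.
\begin{enumerate}
\item Let $U$ be a product neighborhood of a tame end which misses $K$. A realization of $\Fr U$ avoids $K$ if it is homotopic to the inclusion within $\hhat U$, preserving cusps.
\item Let $S_k$ be the cuts of a wild end. For all large $k$, a realization of $S_k$ avoids $K$ if it maps each wall $P$ into $\hull(\Gamma_P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the degree of the given homotopy differs from $w_h$ by a constant, and both vanish far out in $U$. For (2), enlarge $K$ so that Corollary \ref{escape} applies. For each component of $S_k$, lift the homotopy defining $w_h$ to the corresponding cover $N_H$. Its degree is integrable, and it is constant on each component of the preimage of $K$, which misses both surfaces. These components have infinite volume, so the degree vanishes on them. Now push forward to $N$.
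\end{proof}

Let $a$ and $b$ be Lipschitz maps from the walls of $S$ to $\PP$, equivariant for the same action of $\Gamma$. The \emph{mass} of an equivariant Lipschitz homotopy $\mathbf a$ from $a$ to $b$ is the volume of $\beta\mathbf a$. It is at most the volume of $\mathbf a$, by Lemma \ref{jacobian}. Let $\delta(a,b)$ be the infimum of these masses. Then $\delta$ satisfies the triangle inequality, and it is finite by (\ref{join}). If $\beta a$ is Lipschitz, then
\begin{equation}\label{free}
\delta(a,\mu\beta a)=0,
\end{equation}
because the barycenter is constant along the join of two measures with the same barycenter. For realizations $h$ and $h'$ of $S$ in $N$ and $N'$, define
$$\cost(h,h')=\delta(\Phi h,\mu h')+\delta(\Phi'h',\mu h).$$
The cost is additive over the components of $S$.

\begin{proposition}\label{volume}
Let $h$ and $h'$ be realizations in $N$ and $N'$ of the frontier $S$ of a compact region $M$. Then
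\begin{equation}\label{one side}
\|u_{h'}\|_1\le\|u_h\|_1-\int_N|u_h|\,D+\delta(\Phi h,\mu h'),
\end{equation}
and consequently
\begin{equation}\label{two sides}
\int_N|u_h|\,D\le\cost(h,h').
\end{equation}
\end{proposition}

\begin{proof}
Fix a homotopy $\mathbf a$ from $\Phi h$ to $\mu h'$. Truncate $\hhat S$ along horocycles of length $\ep$ and identify the result with $S$. The closed surface $\partial M$ is the union of $S$ with annuli and tori in $\partial N^0$. Extend $h$ over each annulus, inside the cusp and with area $O(\ep)$, using Lemma \ref{annuli}. Map each torus into its cusp with Lipschitz constant $O(\ep)$. The resulting map $h_\ep$ is homotopic to the inclusion of $\partial M$, so it has a compactly supported filling $u_\ep$. The cycle $h-h_\ep$ lies in the cusps and has area $O(\ep)$. Coning it off vertically shows that $\|u_h-u_\ep\|_1=O(\ep)$. Construct $h'_\ep$ and $u'_\ep$ in the same way.

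Extend $\mathbf a$ to a homotopy from $\Phi h_\ep$ to $\mu h'_\ep$. On the tori use the join. For each annulus $A$, the map is already defined on the boundary of the solid torus $A\times[0,1]$, where it has area $O(\ep)$, and we use Lemma \ref{solid torus}. This adds $O(\ep)$ to the mass.

Applying $\beta$ gives a homotopy from $Fh_\ep$ to $h'_\ep$. By uniqueness of fillings its degree is $\pm(u'_\ep-F_*u_\ep)$, where $F_*u_\ep$ is the signed sum of $u_\ep$ over the fibers of $F$. The area formula now gives
$$\|u'_\ep\|_1\le\int_N|u_\ep|\,|\Jac F|+\operatorname{mass}(\mathbf a)+O(\ep).$$
Letting $\ep\to0$ proves (\ref{one side}). Adding the symmetric inequality and using $D'\ge0$ gives (\ref{two sides}).
\end{proof}

\subsection{Straightening}

For an incompressible cut $S$, let $\RR(S)$ be the set of realizations in $N$ which have area at most $20|\chi(S)|$ and map each wall $P$ into $\hull(\Gamma_P)$. Define $\RR'(S)$ in the same way for $N'$. The point of the next lemma is that the area of $h'$ is bounded independently of $h$, and that the constant does not depend on the geometry of $N$ or $N'$.

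\begin{lemma}\label{straighten}
For every realization $h$ of an incompressible cut $S$ in $N$ there is $h'\in\RR'(S)$ such that
$$\delta(\Phi h,\mu h')\le3\Area(h)+C_1,$$
where $C_1$ depends only on $\chi(S)$.
\end{lemma}

\begin{proof}
We may assume that $S$ is connected. Fix a wall $P$ and put $H'=\theta(\Gamma_P)$. Let $g_0$ be the hyperbolic metric on $\hhat S$ and let $\eta>0$ be small. Approximate the measurable metric $g_h+\eta g_0$ almost everywhere by smooth metrics which are uniformly bilipschitz to $g_0$ and equal to $g_0$ near the punctures. By dominated convergence we obtain a conformal structure $X$ of finite type for which
$$E(\Phi h)\le E(h)\le\Area(h)+1 .$$

Fix a piecewise Euclidean pair of pants made of five triangles, in which each boundary component is one edge of length 1. By Bers' theorem and the collar lemma \cite{Buser}, $X$ is quasiconformally equivalent, with dilatation depending only on $\chi(S)$, to a surface assembled from $|\chi(S)|$ copies of this pair of pants, flat cylinders $[0,l]\times\R/\Z$ with $l\ge1$, and flat cylinders $[0,\infty)\times\R/\Z$. A bounded shear puts all the vertices at $0\in\R/\Z$. The equivalence can be taken locally bilipschitz, and conformal near the punctures. We will define a $\theta$-equivariant map $m:P\to\PP$ with universally bounded energy on each piece.

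For each cylinder choose a lift, with coordinates $(s,t)$, and let $\gamma\in H'$ correspond to the translation $t\mapsto t+1$. We choose a point $y\in\hull(H')$ and assign $\gamma^ky$ to the vertices with $t=k$. There are three cases.
\begin{itemize}
\item If $\gamma$ is loxodromic, take $y$ on its axis and put
$$m(s,t)=\sigma_y\big(1+\min(s,l-s),\,t\big).$$
By the estimate following (\ref{spread}), the energy is at most a constant times $\int_0^\infty(1+s)^{-2}ds$. The map $\beta m$ takes values in the axis, so it has zero area.
\item If $\gamma$ is parabolic and the cylinder is finite, put $m(s,t)=\sigma_y(1,t)$. The density of $\mu(\gamma y)$ with respect to $\mu(y)$ is $1+O(d(y,\gamma y))$. So the energy is at most 1 if $y$ is deep enough in the cusp. Again $\beta m$ has zero area.
\item If the cylinder is infinite, normalize so that $\gamma$ is a unit translation of the upper half-space. Let $y$ have large height $z$, let $y(s)$ be the point above it at height $z+s$, and put $m(s,t)=\sigma_{y(s)}(1,t)$. The derivatives of $m$ and $\beta m$ are $O(1/(z+s))$. So both maps are Lipschitz for the cusp metric, and their energies are $O(1/z)$.
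\end{itemize}
Extend these choices equivariantly.

On a triangle with barycentric coordinates $\lambda_j$, whose vertices have been assigned the points $y_1,y_2,y_3$, put $m=\sum\lambda_j^2\mu(y_j)/\sum\lambda_j^2$. This agrees with the definitions on the cylinders. By (\ref{averaging}) it has a universal Lipschitz constant, wherever the points $y_j$ may be. The map $\beta m$ takes values in the geodesic triangle $y_1y_2y_3$. If this triangle is non-degenerate then $\beta m$ is injective: at each of its points the gradients of the three functions $\int b_\xi\,d\mu(y_j)$ span a plane, so they satisfy only one linear relation. Hence $\beta m$ has area at most $\pi$ on each triangle.

Put $h'=\beta m$. It takes values in $\hull(H')$, and its area exceeds $5\pi|\chi(S)|$ by as little as we wish. So $h'\in\RR'(S)$. The energy of $m$ on $X$ is bounded in terms of $\chi(S)$, and by (\ref{join}) and (\ref{free})
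\[
\delta(\Phi h,\mu h')\le\delta(\Phi h,m)+\delta(m,\mu\beta m)\le3\big(\Area(h)+1+E(m)\big).\qedhere
\]
\end{proof}

\begin{theorem}[Bounded Defect]\label{bounded defect}
Let $M$ be a compact region whose frontier is a disjoint union $S\sqcup T$, with $S$ incompressible. Let $k$ and $k'$ be realizations of $T$ in $N$ and $N'$. Then there is $h\in\RR(S)$ such that
$$\int_N|u_{h\cup k}|\,D\le\cost(k,k')+C,$$
where $C$ depends only on $\chi(S)$.
\end{theorem}

\begin{proof}
The sets $\RR(S)$ and $\RR'(S)$ are non-empty by Lemma \ref{straighten}. Put
$$v=\inf_{h\in\RR(S)}\|u_{h\cup k}\|_1,\qquad v'=\inf_{h'\in\RR'(S)}\|u_{h'\cup k'}\|_1,$$
and let $C_2=60|\chi(S)|+C_1$. Choose $h\in\RR(S)$ with $\|u_{h\cup k}\|_1\le v+1$. Lemma \ref{straighten} and (\ref{one side}) give
$$v'\le v+1-\int_N|u_{h\cup k}|\,D+C_2+\delta(\Phi k,\mu k').$$
Exchanging $N$ and $N'$ gives $v\le v'+C_2+\delta(\Phi'k',\mu k)$. Adding the two inequalities proves the theorem with $C=2C_2+1$.
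\end{proof}

\section{Surfaces of small cost}\label{cheap}

An end \emph{has cheap cuts} if it has a neighborhood basis of regions $U_n$ whose frontiers have realizations $h_n$ and $h'_n$ such that $\cost(h_n,h'_n)\to0$, and such that each compact subset of $N^0$ is avoided by $h_n$ for all large $n$.

\subsection{Geometrically finite ends}

\begin{lemma}\label{finite ends}
A geometrically finite end has cheap cuts.
\end{lemma}

\begin{proof}
Let $\Delta$, $H$ and $U_n$ be as in \S\ref{tame}. For $z\in\Delta$ choose a covering map $p$ from the unit disk to $\Delta$ with $p(0)=z$, and let $M_p$ be the M\"obius transformation with the same 2-jet as $p$ at $0$. Writing $(0,t)$ for the point of the upper half-space at height $t$ above $0$, put
$$h_t(z)=M_p(0,t),\qquad h'_t(z)=M_{f\circ p}(0,t).$$
These are the Epstein surfaces of the two Poincar\'e metrics. They are equivariant and do not depend on the choice of $p$. Constants in this proof may depend on the end, but not on $z$ or $t$.

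Since $\Delta/H$ has finite area and $\Delta$ has no punctures, the injectivity radius of $\Delta$ is bounded below. So the maps $M_p^{-1}p$ are univalent on a fixed disk and have the form $\zeta+O(\zeta^3)$, and they lie in a compact family. The same holds for $f\circ p$. It follows that $h_t$ and $h'_t$ are $O(1/t)$-Lipschitz for the Poincar\'e metric, so they define realizations. It also follows that $\hat f=M_{f\circ p}^{-1}fM_p$ is univalent on a fixed disk $|\zeta|<r$, where
$$\hat f(\zeta)=\zeta+a\zeta^3+O(\zeta^4),\qquad a=O(1),\qquad|\hat f(\zeta)-\zeta|\le|\zeta|/2 .$$

Use the coordinates given by $M_p$ and $M_{f\circ p}$, rescaled by $1/t$, so that $h_t(z)$ and $h'_t(z)$ both become $o=(0,1)$. Let $e(\zeta)$ be the unit vector at $o$ pointing to $\zeta$. We estimate $\int e\,d\Phi(o)$ by comparing it with $\int e\,d\mu(o)=0$. The first and second derivatives of $e$, and the density of $\mu(o)$, decay like $|\zeta|^{-2}$, $|\zeta|^{-3}$ and $|\zeta|^{-4}$ respectively. So for $|\zeta|<r/t$ we have
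$$e\big(\hat f(t\zeta)/t\big)-e(\zeta)=de_\zeta(at^2\zeta^3)+O(t^3|\zeta|^2).$$
Under rotation of $\zeta$ the components of the first term have frequencies $\pm1,\pm2,\pm3$, so this term integrates to zero. The error term integrates to $O(t^3\log(1/t))$. The set $|\zeta|\ge r/t$ has measure $O(t^2)$. For $\zeta$ in this set, Lemma \ref{kernel} and the injectivity of $f$ show that $\kappa(\zeta)$ is supported outside the disk of radius $r/(2t)$. Thus $\zeta$ and the support of $\kappa(\zeta)$ are both within visual distance $O(t)$ of $\infty$, and this set contributes $O(t^3)$.

We have shown that $\int b_\xi\,d\Phi(o)$ has gradient $O(t^3\log(1/t))$ at $o$. As $t\to0$ the measures $\pi$ converge to the diagonal measure, uniformly in $z$. So the Hessian is bounded below near $o$, and by (*) we have $\|dF\|\le2$ at $h_t(z)$. Therefore
$$d\big(Fh_t(z),h'_t(z)\big)=O\big(t^3\log(1/t)\big).$$
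Both $Fh_t$ and $h'_t$ are $O(1/t)$-Lipschitz, so the geodesic homotopy between them has volume $O(t\log(1/t))$. By (\ref{free}), $\delta(\Phi h_t,\mu h'_t)\to0$. By symmetry $\cost(h_t,h'_t)\to0$.

Finally fix $n$. The $H$-invariant wall of $\Fr U_n$ lies in a bounded neighborhood of $\hull(H)$. The ray $\{h_s(z):s\le t\}$ ends at $z\in\Delta$ and stays at distance at least $\log(r/t)$ from $\hull(H)$. So for small $t$ it projects into $\hhat U_n$, and these rays give a homotopy from $h_t$ to the conformal boundary. Thus Lemma \ref{avoid}(1) applies to $h_t$ as a realization of $\Fr U_n$.
\end{proof}

\subsection{Degenerate and wild ends}

\begin{lemma}\label{degenerate}
The defect $D$ is integrable over a neighborhood of each degenerate end.
\end{lemma}

\begin{proof}
Let $h_n$ be the pleated surfaces of \S\ref{tame}, regarded as realizations of $R\times\{n\}$. Let $h'_n=\Psi h_n$, with $\Psi$ as in Lemma \ref{bilipschitz}. Both maps have bounded energy for the hyperbolic metric induced by $h_n$, so $\cost(h_n,h'_n)$ is bounded by (\ref{join}). Let $k$ be the inclusion of $\hhat R\times\{0\}$ and let $k'=\phi k$. For the region $R\times[0,n]$, the filling $u_{h_n\cup k}$ equals $1$ on $R\times[0,n-1]$, by Lemma \ref{avoid}(1). Now (\ref{two sides}) bounds the integral of $D$ over this set independently of $n$.
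\end{proof}

\begin{proposition}\label{small cost}
A degenerate end has cheap cuts. So does a wild end with a neighborhood $U$ such that $\int_UD$ and $\int_{\phi(U)}D'$ are finite.
\end{proposition}

\begin{proof}
In the degenerate case let $h_n:X_n\to N$ be the pleated surfaces of \S\ref{tame}. In the wild case let them be any pleated realizations of the cuts $S_n$. By Lemma \ref{avoid} they eventually avoid each compact set. It suffices to find, for each small $\ep>0$, realizations $h'_n$ with $\limsup\cost(h_n,h'_n)=O(\ep)$. The implied constants will depend only on the bound for $|\chi(X_n)|$.

Remove from $X_n$ the cusp neighborhoods, and the collars of geodesics shorter than $\ep$, which are bounded by curves of length $\ep$. Call the remainder $T_n$. The part removed has area $O(\ep)$.

\medskip\noindent\emph{Claim.} Let $p_n\in T_n$ and let $x_n$ be a lift of $h_n(p_n)$. Then $F$ is asymptotically isometric along $x_n$, the map $F'$ is asymptotically isometric along $F(x_n)$, and $d(F'F(x_n),x_n)\to0$.

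\medskip
We may pass to subsequences. Let $H_n$ be the stabilizer of the lift of $h_n$ through $x_n$. By Lemma \ref{pinned}(3) there are two non-commuting loops of bounded length at $p_n$. In the wild case $h_n$ is $\pi_1$-injective, so $x_n$ is $L$-pinned by $H_n$ for some $L=L(\ep)$. In the degenerate case the loops do not commute in $\pi_1(\hhat U_0)$, so $h_n(p_n)$ is at bounded distance from $N^0$. A ball of any fixed radius about it therefore lies in $\hhat U_0$ for large $n$. Hence essential loops of bounded length at $p_n$ are eventually essential in $N$, and again $x_n$ is $L$-pinned.

By Lemma \ref{pinned}(1), and Corollary \ref{escape}(1) in the wild case, the points $h_n(p_n)$ are at bounded distance from embedded balls of fixed radius in $N^0$ which exit the end. Since $D$ is integrable over the end, these balls contain points at which $D\to0$. By Lemma \ref{near isometry}, $F$ is asymptotically isometric along $x_n$. In particular $F(x_n)$ is eventually $(L+1)$-pinned by $\theta(H_n)$.

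In the wild case Corollary \ref{escape}(1), applied to $N'$, shows that $F(x_n)$ exits the corresponding end of $N'$. In the degenerate case we may take $H_n=H$. By Lemma \ref{pinned}(2), $F(x_n)$ is at bounded distance from $\Psi(x_n)$, so it leaves every compact subset of $N'_{\theta(H)}$. It stays near the convex core and near the non-cuspidal part, so a subsequence exits a degenerate end. By the Covering Theorem its projection exits a degenerate end of $N'$, where $D'$ is integrable by Lemma \ref{degenerate}. In both cases the previous paragraph applies to $F'$ along $F(x_n)$.

Conjugate so that $x_n=o$. Along a subsequence $F'F$ converges to an isometry $G$, and the pleated surfaces based at $p_n$ converge to a pleated surface of finite area through $o$, carrying a non-abelian Kleinian group $H_\infty$. Since $F'F$ commutes with $\Gamma$, the isometry $G$ commutes with $H_\infty$. So $G$ fixes the limit set of $H_\infty$ pointwise, and hence fixes $\hull(H_\infty)$ pointwise. This hull contains $o$, and the claim follows.

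\medskip
Put $h'_n=Fh_n$ on $T_n$. By the claim, for large $n$ the curves $h'_n(\partial T_n)$ and $F'h'_n(\partial T_n)$ have length $O(\ep)$. Use Lemma \ref{annuli} to extend $h'_n$ over the collars and cusps, with area $O(\ep)$.

We now construct the two homotopies in the definition of cost. Over $T_n$, the join from $\Phi h_n$ to $\mu h'_n$ has zero mass. For the other homotopy over $T_n$, take the join from $\Phi'h'_n$ to $\mu F'h'_n$, followed by the image under $\mu$ of the geodesic homotopy from $F'h'_n$ to $h_n$. By the claim its mass tends to $0$. In both homotopies the track of $\partial T_n$ has area $O(\ep)$.

Near each puncture use the join, on a neighborhood so small that its volume and the area of its boundary track are less than $\ep$. What remains of $X_n$ is a bounded number of compact annuli $A$. Each homotopy is already defined on $\partial(A\times[0,1])$, where it has area $O(\ep)$ because $\Phi$, $\Phi'$ and $\mu$ are 1-Lipschitz. Lemma \ref{solid torus} extends it with mass $O(\ep)$. Thus $\cost(h_n,h'_n)\le O(\ep)+o(1)$.
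\end{proof}

\section{Proof of the ending lamination theorem}

Call a region $U$ \emph{cheap} if the following holds for every compact $K\subset N^0$ and every $\eta>0$. There are a region $V\subset\operatorname{int}(U)\setminus K$ such that $\overline{U\setminus V}$ is compact, and realizations $k$ and $k'$ of $\Fr V$, such that $k$ avoids $K$ and $\cost(k,k')<\eta$. A compact region is cheap, with $V=\emptyset$.

\begin{proposition}\label{all cheap}
Every region in $N^0$ or $(N')^0$ is cheap.
\end{proposition}

\begin{proof}
The ends of a non-compact region form a non-empty countable compact space. Its last non-empty Cantor--Bendixson derivative is finite. Let $\alpha$ be the order of this derivative and $n$ its cardinality. We argue by transfinite induction on $(\alpha,n)$, in the lexicographic order, for both manifolds at once.

Let $U$ be a non-compact region in $N^0$, and let $e$ be an end in its last derivative. For any region $U_i\subset\operatorname{int}U$ which is a neighborhood of $e$, the region $W_i=\overline{U\setminus U_i}$ is compact or has a smaller pair $(\alpha,n)$. So $W_i$ and $\phi(W_i)$ are cheap.

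We claim that $e$ has cheap cuts. If $e$ is tame, this is Lemma \ref{finite ends} or Proposition \ref{small cost}. Suppose that $e$ is wild, with neighborhoods $U_i$ and cuts $S_i$. Let $k_0$ be the inclusion of $\hhat{\Fr U}$ and let $k'_0=\phi k_0$. Given a compact set $K\subset U$, choose $i$ so large that $U_i\subset\operatorname{int}(U)\setminus K$ and every member of $\RR(S_i)$ avoids $K$. This is possible by Lemma \ref{avoid}(2). Choose $V$, $k$ and $k'$ for the cheap region $W_i$, with this $K$ and $\eta=1$.

The compact region $M=\overline{W_i\setminus V}$ contains $K$ and has frontier $S_i\sqcup\Fr V\sqcup\Fr U$. For every $h\in\RR(S_i)$ the filling $u_{h\cup k\cup k_0}$ equals $1$ on $K$. So Theorem \ref{bounded defect} gives
$$\int_KD\le\cost(k_0,k'_0)+1+C .$$
Since $\chi(S_i)$ is bounded, the right side is bounded independently of $K$. Thus $\int_UD$ is finite, and by symmetry so is $\int_{\phi(U)}D'$. Proposition \ref{small cost} now proves the claim.

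Given $K$ and $\eta$, choose a neighborhood $U_i\subset\operatorname{int}(U)\setminus K$ of $e$ whose frontier has realizations of cost less than $\eta/2$, the one in $N$ avoiding $K$. Then choose $V$ for the cheap region $W_i$, with $K$ and $\eta/2$. The region $U_i\sqcup V$ shows that $U$ is cheap.
\end{proof}

\begin{proof}[Proof of the main theorem]
Apply Proposition \ref{all cheap} to $U=N^0$, a closed ball $K$, and $\eta>0$. We obtain a compact region containing $K$ and realizations $k,k'$ of its frontier such that $u_k=1$ on $K$ and $\cost(k,k')<\eta$. By (\ref{two sides}), $\int_KD<\eta$. Since $\eta$ is arbitrary, $D$ vanishes on $K$. By Lemma \ref{near isometry}, $F$ is an isometry of $\Hyp^3$. It is $\theta$-equivariant, so it descends to an isometry $N\to N'$ in the homotopy class of $\phi$.
\end{proof}

\section{Corollaries}\label{corollaries}

The Rigidity Theorem follows at once, after reversing the orientation of $N'$ if necessary.

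\begin{proof}[Proof of the Gluing Theorem]
Let $M$ be the glued manifold. The gluing surfaces are incompressible in $M$, and finite connected unions of pieces are irreducible and atoroidal, hence hyperbolizable. Because the pieces are acylindrical, no non-trivial element of $\pi_1(M)$ fixes two adjacent edges of the Bass--Serre tree. So no essential loop can be homotoped out of every compact subset of $M$.

It follows that the maximal bordification of $M$ in the sense of \cite{Cremaschi} has empty boundary. Cremaschi's Theorem 1 states that a manifold with such an exhaustion is hyperbolic unless its bordification contains a doubly peripheral annulus, so $M$ is hyperbolic. It also follows that a hyperbolic metric on $M$ has no cusps and no tame ends. The ends of $M$ are those of the tree, and the gluing surfaces show that they have bounded genus. The Rigidity Theorem now gives uniqueness.
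\end{proof}

Finally we show that the bound on Euler characteristics is needed. The deformations come from a wandering subset of the limit set, a mechanism due to Sullivan \cite{Sullivan}.

\begin{proposition}
There is a hyperbolic 3-manifold $N$ such that $N^0$ has exactly one end, this end is not tame and has a neighborhood basis with incompressible frontiers, and some homeomorphism from $N^0$ to the non-cuspidal part of a hyperbolic 3-manifold is not homotopic to an isometry.
\end{proposition}

\begin{proof}
Let $\alpha\subset\Chat$ be an arc of positive area through $\infty$. By He and Schramm \cite{HS2}, the 7-regular triangulation of the plane is the nerve of a circle packing whose carrier is any prescribed simply connected proper subdomain of the plane. Take the carrier to be $\Chat\setminus\alpha$. The circles of the packing and the dual circles through the corners of its interstices bound a right-angled polyhedron $\Pi$. Let $W$ be its reflection group. Send the reflections in the two kinds of faces to the two generators of $(\Z/2)^2$, and let $\Gamma$ be the kernel. It is torsion-free, orientation-preserving and infinitely generated.

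The manifold $N^0$ is made of four copies of $\Pi$, truncated at the tangency points. It has one end, which is not tame because $\Gamma$ is infinitely generated. An embedded cycle of length $n$ in the nerve gives an ideal $n$-gon in $\Pi$ with sides on $n$ disjoint faces. The reflections in these faces generate a free product of groups of order two, so the preimage of the $n$-gon in $N^0$ is incompressible. Larger and larger cycles give the required neighborhood basis.

The closure of $\Pi$ meets $\Chat$ in the tangency points and in $\alpha$, where they accumulate. So the limit set is $\Chat$. The arc $\alpha$ misses all the closed disks, so its $W$-translates are disjoint. A non-zero Beltrami coefficient on $\alpha$ therefore extends to a $W$-invariant one. The corresponding quasiconformal conjugacy induces a homeomorphism from $N^0$ to the non-cuspidal part of another hyperbolic manifold. If this were homotopic to an isometry, the conjugacy would agree with a M\"obius transformation on the limit set, which is all of $\Chat$. This is impossible.
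\end{proof}

\end{document}
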